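\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem*{qst}{Question}
\newtheorem*{rmk*}{Remark}

\title[Invariant pencils and holomorphic models]{Invariant pencils and holomorphic models of plane rational maps}
\author{Claude}
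\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37F80, Secondary: 14E05, 14Q10}

\begin{document}

\begin{abstract}
We prove that a dominant rational self-map of the complex projective plane which preserves a pencil of curves preserves one whose degree is bounded by a computable function of the degree of the map. We prove a similar bound for holomorphic models of non-invertible maps, outside a class of skew products for which no such bound exists. We deduce algorithms deciding whether a map with algebraic coefficients preserves a fibration, and whether it has a holomorphic model. This answers both parts of a question of Favre.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Two birational properties greatly simplify the study of a dominant rational map $F:\P^2\dashrightarrow\P^2$. If $F$ preserves a fibration, its dynamics is assembled from one-dimensional maps. If $F$ has a \emph{holomorphic model}, that is, if it becomes holomorphic on a normal compact surface birational to the plane, then indeterminacy points disappear, and in the non-invertible case the structure theory of Nakayama~\cite{Nak} applies. Neither property can be read off from the formulas defining $F$. In his study of holomorphic models, Favre raised the following problem~\cite[Question~4]{Fav}.

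\begin{qst}
Can an algorithm decide whether $F$ has a holomorphic model? Can an algorithm decide whether $F$ preserves a fibration?
\end{qst}

A search through all models, or all pencils, confirms a positive answer in finite time. The difficulty is to know when to stop. The purpose of this paper is to show that both algorithms exist, and that they come in most cases from uniform bounds.
$$\diamond$$
The second question is the discrete form of Poincar\'e's problem on rational first integrals of foliations. For foliations there is no uniform bound: the pencils $x^py^q=\mathrm{const}$ define foliations of degree one, and Lins Neto~\cite{LN} gave much more rigid examples. We refer to~\cite{PP} for recent work on that problem.

For birational maps, Cantat, D\'eserti and Xie~\cite{CDX} bounded the degree of the invariant pencil of a Halphen or Jonqui\`eres twist in terms of the degree of the map. Their setting is that of a group of isometries of a hyperbolic space. For non-invertible maps, Dabija and Jonsson~\cite{DJ} classified the pencils preserved by endomorphisms of $\P^2$, Favre and Pereira~\cite{FP} classified invariant foliations, and a sufficient criterion for the existence of an invariant fibration is given in~\cite{DGL}. To our knowledge, no degree bound was known for non-invertible rational maps.

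Let $d$ be the degree of $F$ and $e$ its topological degree. A \emph{pencil} is a rational function $\varpi$ with irreducible general fiber. It is \emph{rational} if this fiber has genus zero. It is \emph{preserved} by $F$ if $\varpi\circ F=g\circ\varpi$ for some $g:\P^1\to\P^1$, and we then put $a=\deg g$.

\begin{thmA}
There is a computable function $N(d)$ with the following property. If a dominant rational map of $\P^2$ of degree $d$ preserves a pencil, then it preserves a pencil of degree at most $N(d)$. If moreover $e\ge2$, every invariant pencil with $a=1$ has degree at most $N(d)$.
\end{thmA}

One cannot bound all invariant pencils, since $(x^2,y^2)$ preserves $x^py^q$ for all coprime $p,q$. The next statement follows at once, and contrasts with Lins Neto's examples.

\begin{corB}
The dominant maps of degree $d$ which preserve a pencil form a constructible set. In an irreducible family, if a Zariski dense set of members preserve a pencil, then so does the general member.
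\end{corB}

The rationality of the surface matters here. On the Kummer surface of an abelian surface $A$, the map induced by multiplication by $2$ preserves a fibration exactly when $A$ contains an elliptic curve, and this is not a constructible condition.

We turn to holomorphic models. The \emph{size} of a model, defined in~\S\ref{s:bounded}, counts the blow-ups and the degrees of the contracted plane curves needed to reach it from $\P^2$.

\begin{thmC}
There is a computable function $M(d)$ with the following property. Suppose that $F$ has degree $d$, that $e\ge2$, and that $F$ preserves no rational pencil with $a=1$. If $F$ has a holomorphic model, then it has one of size at most $M(d)$.
\end{thmC}

Both restrictions are needed. There are quadratic birational maps with holomorphic models realizing infinitely many asymptotic degrees~\cite{BK}, so these models have unbounded size. We shall also see that $(tx,(x-1)y^2)$ has a holomorphic model exactly when $t$ is a root of unity. In the two excluded cases, arithmetic takes the place of the uniform bound.

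\begin{thmD}
There are algorithms which, given a dominant rational map of $\P^2$ with coefficients in $\overline{\Q}$, decide whether it preserves a fibration and whether it has a holomorphic model.
\end{thmD}

Our bounds come from elimination of quantifiers. We make no claim about their order of magnitude.
$$\diamond$$
The proofs use the action of $F$ on the set of all prime divisors over the plane, in which the plane curves form an almost invariant subset. For birational maps this point of view was developed by Cantat and Cornulier~\cite{CC}. An invariant pencil or a holomorphic model singles out a finite set of plane curves which is almost stable under taking preimages. When $e\ge2$, such a set can only be complicated if it contains a long chain of curves, each being the only preimage of the next. Our key observation, Proposition~\ref{p:chain}, is that a long chain produces an invariant pencil of small degree. The use of monomials in the equations of the curves is reminiscent of Cantat's theorem on invariant hypersurfaces~\cite{Can}.

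For the birational case of Theorem~D we follow the reduction indicated in~\cite{Fav}, and make the stabilization procedure of Diller and Favre~\cite{DF} effective. The height inequality used there is of a type due to Kawaguchi~\cite{Kaw} and Xie~\cite{Xie}.

There are three sections. The first sets up the action on prime divisors and studies chains. The second proves Theorem~A. The third proves Theorems~C and~D.

\section{Prime divisors over the plane}

\subsection{The action of a rational map}
~\medskip

\noindent\emph{Primes}.
Let $K=\C(\P^2)$. A \emph{model} is a normal compact complex surface with a bimeromorphic map to $\P^2$. A \emph{prime} is a divisorial valuation of $K$, that is, an irreducible curve in some model. We write $\cD(X)$ for the set of irreducible curves of a model $X$. Primes in $\cD(\P^2)$ are called \emph{plane curves}. The other ones are \emph{exceptional}, and they are rational curves. By Grauert's theorem, removing from $\cD(X)$ a finite negative definite set of curves gives the set of curves of a model.

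For a prime $E$, define the prime $F(E)$ and the integer $m(E)$ by $\ord_E\circ F^*=m(E)\ord_{F(E)}$. Let $r(E)$ be the degree of $E\to F(E)$. Then
$$\sum_{F(E')=E}m(E')\,r(E')=e .$$
A set $S$ of primes is \emph{totally invariant} if $F^{-1}(S)=S$. A finite set with $F^{-1}(S)\subset S$ is totally invariant, and $F$ permutes it. If $m(E)>1$, we say that $E$ is \emph{ramified} and that $F(E)$ is a \emph{branch prime}. A plane curve is \emph{contracted} if its image is exceptional. Ramified and contracted plane curves lie in the Jacobian curve, which has degree $3d-3$.

\begin{lem}\label{l:model}
A model $X$ is holomorphic for $F$ if and only if $\cD(X)$ is totally invariant, and $F$ is then finite on $X$. If $X$ is holomorphic for $F^k$, then $\bigcup_{i<k}F^{-i}\cD(X)$ is the set of curves of a holomorphic model for $F$.
\end{lem}

\begin{proof}
If $F$ is holomorphic on $X$, then $F^*$ multiplies Mumford's intersection form by $e$. It is therefore bijective on numerical classes, and no curve is contracted. So $F$ is finite and $\cD(X)$ is totally invariant. Conversely, a point of indeterminacy is the center of a prime outside $\cD(X)$ whose image is in $\cD(X)$. For the last claim, take the normalized graph of $(F,\dots,F^{k-1})$ in $X^k$; compare~\cite{Sal}.
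\end{proof}

\noindent\emph{Classes}.
We use Cartier and $\mathrm{L}^2$ classes on the Riemann--Zariski space as in~\cite{BFJ}. Let $L$ be the class of a line and $\deg\al=L\cdot\al$. The operators $F^*$ and $F_*$ are adjoint, and $F_*F^*=e$. Nef classes satisfy
\begin{equation}\label{e:hodge}
\al\cdot\beta\le\deg\al\,\deg\beta,\qquad
(H^2)(\al\cdot\beta)\le2(H\cdot\al)(H\cdot\beta).
\end{equation}
The \emph{class} of a non-constant function $u\in K$ is the nef Cartier class $Q$ of its fibers. The class of $u\circ F$ is $F^*Q$. Let $\la=\lim(\deg F^n)^{1/n}$ be the asymptotic degree. Xie~\cite[\S1.2]{Xie} proved that $\deg F^2\le4\la\deg F$. Applied to $F^n$, this reads
\begin{equation}\label{e:xie}
\deg F^{2n}\le4\la^n\deg F^n .
\end{equation}

\noindent\emph{Pencils}.
Let $\varpi$ be an invariant pencil with class $P$ and base map $g$. Let $b$ be the degree of $F$ on a general fiber. Then $F^*P=aP$, $F_*P=bP$, $e=ab$ and $\la=\max\{a,b\}$, see~\cite[\S3]{Fav}.

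A prime $E$ is \emph{horizontal} if $\varpi$ is non-constant on it, and we let $w(E)=P\cdot E$ be the degree of $\varpi|_E$. Otherwise $E$ lies over a point $x\in\P^1$ with some multiplicity $n(E)$, and
\begin{equation}\label{e:mult}
m(E)\,n(F(E))=\deg_x(g)\,n(E).
\end{equation}
The \emph{components} of a fiber are the plane curves lying over the corresponding point. The fields $F^*K$ and $\C(\varpi)$ are linearly disjoint over $\C(g\circ\varpi)$. Hence a prime over $x$ has a preimage over \emph{each} point of $g^{-1}(x)$.

\begin{lem}\label{l:unique}
Suppose $e\ge2$.
\begin{enumerate}
\item The Cartier classes fixed by $F^*$ span at most a line. In particular $F$ preserves at most one pencil with $a=1$, and if an iterate preserves one, so does $F$.
\item If $a=1$, there cannot be two totally invariant primes over the same point.
\end{enumerate}
\end{lem}

\begin{proof}
Fixed classes satisfy $\al\cdot\beta=e\,\al\cdot\beta$, so they span an isotropic subspace. The Hodge index theorem gives (1).

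For (2), let $C$ and $C'$ be two such primes. They are unramified by~\eqref{e:mult}. Take a smooth model which contains them and on which $\varpi$ is a morphism. There is a unique $\Q$-divisor $W$ supported in their fiber, with coefficient $1$ on $C$ and $0$ on $C'$, and orthogonal to the other curves of this fiber. Zariski's lemma gives $W^2<0$. The divisor $F^*W$ has the same defining properties on a higher model. So $F^*W=W$, which contradicts (1), since fixed classes are isotropic.
\end{proof}

\subsection{Bounded objects}\label{s:bounded}
The \emph{size} of a plane curve is its degree. The size of an exceptional prime is the least number of point blow-ups needed to extract it. The size of a finite set of primes is the sum of their sizes. The size of a model $X$ is that of the symmetric difference of $\cD(X)$ and $\cD(\P^2)$. A number, a degree or a size is \emph{bounded} if it is at most a computable function of $d$.

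\begin{lem}\label{l:compact}
Let a constructible set $Z$ be covered by an increasing sequence of constructible sets $Z_n$. Then $Z\subset Z_n$ for some $n$. If $Z$ and the $Z_n$ are defined over $\overline\Q$ and given by an algorithm, then $n$ can be computed.
\end{lem}

\begin{proof}
An irreducible complex variety is not a countable union of proper subvarieties. The first claim follows by Noetherian induction. Each inclusion $Z\subset Z_n$ can be tested by elimination of quantifiers.
\end{proof}

Maps, curves and sequences of blow-ups of given size are parameterized by constructible sets. Resolutions, intersection numbers and orders of vanishing are computed by algebraic operations, so they give effectively constructible conditions. This applies to the condition that $F$ has a holomorphic model of size at most $n$. It also applies to the condition that $F$ preserves a pencil of degree at most $n$, which means that $du\wedge d(u\circ F)=0$ for a non-constant $u$ of degree at most $n$.

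We use the following consequences of Lemma~\ref{l:compact} freely. Images and preimages of bounded primes are bounded. Bounded maps and bounded curves have bounded resolutions. On a bounded model, the matrices of $F^*$ and of the intersection form are bounded.

\begin{lem}\label{l:exc}
Let $\cB$ be a set of exceptional primes of bounded cardinality, which contains every exceptional prime that $F$ maps into it. Then $\cB$ is the union of a bounded set and a totally invariant set.
\end{lem}

\begin{proof}
The primes whose whole backward orbit lies in $\cB$ form a totally invariant set. Any other prime of $\cB$ equals $F^j(C)$ for a contracted plane curve $C$ and some $j\le\#\cB$.
\end{proof}

\subsection{Chains}
A \emph{chain} of length $n$ is a sequence of distinct plane curves $C_0,\dots,C_n$ such that $F^{-1}(C_{i+1})=\{C_i\}$ and $m(C_i)=1$ for all $i<n$.

\begin{prop}\label{p:chain}
There are computable functions $n_0(d,c)$ and $N_0(d,c)$ with the following property. Suppose $e\ge2$ and $\la\le e$. If $F$ has a chain of length $n_0$ with $\deg C_0\le c$, then $F$ preserves a pencil with $a=1$ of degree at most $N_0$.
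\end{prop}

\begin{proof}
Let $k\ge1$ be an integer to be chosen, and consider a chain of length $n=(6d+2)k$. Let $s$ be minimal with $n<2^s$, and put $\varepsilon=(4^sd)^s$. By~\eqref{e:xie} we have $\deg F^{2^j}\le4^jd\,e^{2^j}$. Binary expansion then gives $\deg F^i\le\varepsilon e^i$ for $i\le n$. The map $F^i:C_0\to C_i$ has degree $e^i$. Hence $e^i\deg C_i\le c\deg F^i$, and $\deg C_i\le c\varepsilon$.

Let $f_i$ be an equation of $C_i$. Let $h_j$ be equations of the contracted curves, of which there are at most $3d$. Lifting $F$ to $\C^3$, we have up to a constant
$$f_i\circ F=f_{i-1}\prod_jh_j^{\nu_{i,j}},\qquad 0\le\nu_{i,j}\le dc\varepsilon .$$
Consider the following linear system in $x_k,\dots,x_n$:
$$\sum_ix_i\deg C_i=0,\qquad\sum_ix_i\,\nu_{i-l,j}=0\quad\text{for all $j$ and }0\le l<k .$$
It has at most $3dk+1$ equations and at least $2(3dk+1)$ unknowns. Siegel's lemma gives a non-zero integer solution with $|x_i|\le(n+1)dc\varepsilon$. The function $u=\prod f_i^{x_i}$ is non-constant, and $u\circ F^l$ is proportional to $\prod f_{i-l}^{x_i}$ for $0\le l\le k$. Its class $Q$ therefore satisfies
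$$\deg F^{l*}Q\le\beta:=(n+1)^2dc^2\varepsilon^2\qquad(0\le l\le k).$$

Since $\log\beta=O(\log^2k)$, we can choose $k=k(d,c)$ with $\beta^2<2^{k-1}$. By~\eqref{e:hodge},
$$e^{k-1}\,Q\cdot F^*Q=F^{(k-1)*}Q\cdot F^{k*}Q\le\beta^2 .$$
The integer $Q\cdot F^*Q$ must vanish. So the Stein factorization of $u$ is an invariant pencil, of degree at most $\beta$. Finally $a^k\le\deg F^{k*}Q<2^k$, so that $a=1$.
\end{proof}

Let $\Sigma$ be the set of plane curves which are images of a ramified plane curve or of an exceptional prime. This set is bounded. The preimages of a plane curve outside $\Sigma$ are unramified plane curves. For a finite set $\cR$ of plane curves, put
$$\cR^+=\{F^n(C)\ :\ n\ge0,\ C\in\Sigma,\ \text{and }C,F(C),\dots,F^n(C)\in\cR\}.$$

\begin{lem}\label{l:graph}
Suppose that $F^{-1}(C)\subset\cR$ for all but a bounded number of $C\in\cR$. Suppose also that the length of a chain in $\cR$ is at most a computable function of $d$ and $\deg C_0$. Then $\cR^+$ is bounded.
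\end{lem}

\begin{proof}
Let $s$ be the number of $C\in\cR$ with $F^{-1}(C)\not\subset\cR$. The preimages of the other $\#\cR-s$ curves are disjoint non-empty subsets of $\cR$. So at most $s$ of these curves have several preimages. Thus at most $2s+\#\Sigma$ curves of $\cR$ lie in $\Sigma$ or have several preimages.

These curves cut an injective orbit segment in $\cR$, issued from $\Sigma$, into a bounded number of chains. The first chain starts at a bounded curve. By induction, each chain starts at a bounded curve and has bounded length.
\end{proof}

\section{Invariant pencils}

Until \S\ref{s:proofA} we assume that $e\ge2$ and that $F$ preserves a pencil $\varpi$, with class $P$ and degree $N$. In particular $\la\le e$. If $a\ge2$, let $\cE\subset\P^1$ be the largest finite set with $g^{-1}(\cE)=\cE$. It has at most two points. If $a=1$, put $\cE=\emptyset$.

\subsection{Components of the fibers}

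\begin{prop}\label{p:fibers}
Either $F$ preserves a bounded pencil with $a=1$, or there is a bounded set $\cA$ of plane curves with the following properties. Every fiber has at most one component outside $\cA$, and the fibers over $\cE$ have none.
\end{prop}

\begin{proof}
Let $\cR$ be the set of components of the reducible fibers and of the fibers over $\cE$. If a fiber has two components outside $\Sigma$, then all fibers mapped to it are reducible. Hence a curve $C\in\cR$ with $F^{-1}(C)\not\subset\cR$ either lies in $\Sigma$, or is the only component outside $\Sigma$ of a reducible fiber. There are at most $2\#\Sigma$ such curves.

We run the proof of Lemma~\ref{l:graph}, bounding each of the successive chains by Proposition~\ref{p:chain}. Either this produces a bounded pencil with $a=1$, or it shows that $\cA:=\cR^+$ is bounded.

Let $\cR'$ consist of the curves of $\cR\setminus\cA$ whose fiber lies over $\cE$ or has two components outside $\cA$. These curves are not in $\Sigma$, and their preimages are not in $\cA$. So $F^{-1}(\cR')\subset\cR'$. For some iterate $F^k$, each curve of $\cR'$ is therefore totally invariant and unramified. The point below it is totally invariant by $g^k$, and~\eqref{e:mult} gives $a=1$. Then $\cE$ is empty, and Lemma~\ref{l:unique}(2) shows that $\cR'$ is empty.
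\end{proof}

In the next two subsections we assume that such a set $\cA$ exists.

\subsection{Non-invertible action on the base}

\begin{prop}\label{p:a2}
If $a\ge2$, then $F$ preserves a bounded pencil.
\end{prop}

We rely on the following criterion, whose proof comes after that of the proposition.

\begin{lem}\label{l:form}
Let $F$ be any dominant map with $e\ge2$. Let $K'/K$ be a cyclic extension of degree $q$ with generator $\sigma$, and let $\zeta$ be a primitive $q$-th root of unity. Suppose that $F$ has a lift $F'$ commuting with $\sigma$, and that a logarithmic $1$-form $\al\ne0$ of $K'$ satisfies $\sigma^*\al=\zeta\al$ and $F'^*\al=\mu\al$. Then $F$ preserves a pencil in each of the following cases:
\begin{enumerate}
\item $q\le2$ and $\mu\in\Z$;
\item $q=2$ and $\al$ is holomorphic;
\item $q\in\{3,4,6\}$, $\al$ is holomorphic, and $\mu\in\Z[\zeta]$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition~\ref{p:a2}]
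Let $c$ bound the degrees of the curves in $\cA$, and of the ramified and contracted curves.

\smallskip
\noindent{\bf 1.} Suppose that all components of the fiber over some $x\notin\cE$ have degree at most $dc$. The set $\{x\}\cup g^{-1}(x)\cup g^{-2}(x)$ has at least three points, and the reduced fibers over them have bounded degree. Restrict $\varpi$ to a general line. By the Riemann--Hurwitz formula, three reduced fibers have total degree at least $N+2$. So $N$ is bounded.

\smallskip
\noindent{\bf 2.} Otherwise, the fiber over each $x\notin\cE$ has a component $C_x$ of degree greater than $dc$. It is the only component outside $\cA$, and it is neither ramified nor contracted. Its image has degree greater than $c$, so $F(C_x)=C_{g(x)}$. Put $n(x)=n(C_x)$. By~\eqref{e:mult},
$$n(g(x))=\deg_x(g)\,n(x).$$
Thus $g$ is a self-covering of degree $a\ge2$ of the orbifold $(\P^1\setminus\cE,n)$, whose Euler characteristic must vanish.

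These orbifolds are well known~\cite{Mil}. Ours is the quotient of $B=\C/\Lambda$ by $t\mapsto\zeta t$, where $\zeta$ has order $q$. Either $\Lambda$ has rank two and $q\in\{2,3,4,6\}$, or $\Lambda$ has rank one and $q\le2$. The map $g$ lifts to an affine map of $B$ commuting with $t\mapsto\zeta t$. Its derivative $\mu$ satisfies $\mu\Lambda\subset\Lambda$ and $|\mu|\le a\le d^2$.

Put $K'=K\otimes_{\C(\varpi)}\C(B)$, and let $\al$ be the pull-back of $dt$. Then $F$ lifts to $K'$, and we are in one of the cases of Lemma~\ref{l:form}.

We claim that all these data are bounded. By Abhyankar's lemma, $K'/K$ is unramified along every $C_x$, hence along every plane curve outside $\cA$. So $K'=K(z)$, where $\sigma z=\zeta z$ and $u=z^q$ is a bounded function. The lift is given by $F'^*z=vz$ with $v^q=(u\circ F)/u$, so $v$ is bounded. Finally $\al=z\beta$ for a rational $1$-form $\beta$ on $\P^2$. Since $\al$ is logarithmic and has poles only over $\cE$, the polar divisor of $\beta$ is bounded. Hence so is $\beta$.

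The maps of degree $d$ with $e\ge2$ which carry such bounded data $(q,u,v,\beta,\mu)$ form an effectively constructible set. Note here that $\mu$ ranges over a finite set in cases (1) and (3). By Lemma~\ref{l:form}, each of these maps preserves a pencil. By Lemma~\ref{l:compact}, each preserves a bounded one.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:form}]
It suffices to find a subfield of $K'$ of transcendence degree one which is stable under $F'^*$ and $\sigma$. Indeed, the algebraic closure in $K$ of its $\sigma$-invariant part then defines an invariant pencil. Let $X'$ be a smooth projective model of $K'$.

Suppose first that $X'$ has no holomorphic $1$-form, so that we are in case (1). Then $d\log$ identifies the space of logarithmic forms with $\C\otimes(K'^*/\C^*)$. As $\mu$ and $\zeta$ are rational, we can replace $\al$ by a common eigenvector of the form $d\log\phi$. The field $\C(\phi)$ is then stable.

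Suppose now that $X'$ is irregular. If its Albanese image is a curve, we take the function field of that curve. Otherwise $X'$ has non-negative Kodaira dimension. It is not of general type, since $e\ge2$. If its Kodaira dimension is one, we use the Iitaka fibration.

In the remaining case we may assume that $X'$ is an abelian surface, on which $F'$ and $\sigma$ are affine. Let $\zeta_1,\zeta_2$ be the eigenvalues of $\sigma^*$ on $H^{1,0}$. As the quotient is rational, none of $\zeta_1$, $\zeta_2$, $\zeta_1\zeta_2$ equals $1$. This excludes $q\le2$. So we are in case (3), say with $\zeta_1=\zeta$, and $\zeta$ is not an eigenvalue of $\sigma^*$ on $H^{0,1}$. The space
$$\{\gamma\in H^1(X',\C)\ :\ \sigma^*\gamma=\zeta\gamma,\ F'^*\gamma=\mu\gamma\}$$
is therefore contained in $H^{1,0}$. It is non-zero and defined over $\Q(\zeta)$, so it contains a non-zero form with periods in $\Z[\zeta]$. Integrating this form gives an equivariant map onto the elliptic curve $\C/\Z[\zeta]$.
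\end{proof}

\subsection{Invertible action on the base}

\begin{prop}\label{p:a1}
If $a=1$, then $N$ is bounded.
\end{prop}

Here $b=e=\la$, so $e<\la^2$ and $F_*P=\la P$. By~\cite{BFJ} there is a nef class $\eta$ with $\eta^2=0$, $\eta\cdot P=1$ and $F^*\eta=e\eta$, such that
\begin{equation}\label{e:conv}
e^{-k}F^{k*}Q\to(Q\cdot P)\,\eta\quad\text{for every Cartier class }Q .
\end{equation}

\begin{lem}\label{l:axis}
One has $0<\deg\eta\le6d/N$.
\end{lem}

\begin{proof}
Put $h=\deg\eta$, and write $L=N\eta+hP+u$ with $u$ orthogonal to $P$ and $\eta$. Then $0\le-u^2=2Nh-1$. Since $F_*\eta=\eta$ and $F_*P=eP$, the negative definite space $\{P,\eta\}^\perp$ is stable under $F^*$. Thus $|u\cdot F^*u|\le\sqrt e\,|u^2|$, and
$$d=L\cdot F^*L=(e+1)Nh+u\cdot F^*u\ge(\sqrt e-1)^2Nh\ge Nh/6 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:a1}]
Since $b\ge2$, the general fiber has genus $\gamma\le1$. Let $\cB$ be the set of horizontal exceptional primes. Compute the Picard number of a resolution of the pencil in two ways, by counting blow-ups and by the Shioda--Tate formula. This gives
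$$\#\cB=1+\rho_0+\sum_{x\in\P^1}\big(\#\{\text{components over }x\}-1\big),$$
where $\rho_0=0$ if $\gamma=0$, and $\rho_0\le8$ if $\gamma=1$. Hence $\#\cB\le\#\cA+9$.

Let $\cT$ be a finite totally invariant set of horizontal primes, and put $w(\cT)=\sum_{E\in\cT}w(E)$. The map between two general fibers is totally ramified at the $w(\cT)$ points cut out by $\cT$. So $w(\cT)\le2-2\gamma$ by the Riemann--Hurwitz formula. We take $\cT$ maximal. By Lemma~\ref{l:exc}, the set $\cB\setminus\cT$ is bounded.

\medskip
\noindent{\bf 1.} Suppose $\cB\cap\cT=\emptyset$. Then $P$ is determined in a bounded smooth model $Y$. By Lemma~\ref{l:unique}(1), the integral classes of $Y$ fixed by $F^*$ form a lattice of rank one. It is the kernel of a bounded integer matrix, so it has a bounded generator $P_0$. We have $P=kP_0$, and it remains to bound $k$. If $\gamma=0$, then $K_Y\cdot P=-2$ and $k\le2$.

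Suppose $\gamma=1$ and $k\ge2$. Every zero-cycle on the generic fiber has degree divisible by $k$. We use standard facts on rational elliptic surfaces, see~\cite[Chapter~V]{CD} and~\cite{MP}. As there is no section, the relatively minimal model has exactly one multiple fiber, say over $x_0$. The Jacobian fibration is rational and has semistable reduction at $x_0$. It has between $2$ and $12$ singular fibers, and when there are only two, both are additive.

By~\eqref{e:mult}, the image of a prime of multiplicity one has multiplicity one. So $g$ fixes $x_0$. Moreover $g$ permutes the singular fibers of the Jacobian, because $F$ induces an isogeny. Thus $g$ preserves a set of between $3$ and $13$ points, and $g^p=\mathrm{id}$ for $p=13!$. Then $F^p$ is a self-map of degree $e^p$ of the generic fiber. Its fixed points form a zero-cycle of positive degree at most $(e^{p/2}+1)^2$. This bounds $k$.

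\medskip
\noindent{\bf 2.} Suppose $\cB\cap\cT\ne\emptyset$. Then $\gamma=0$, and $w(\cT)$ equals $1$ or $2$.

\smallskip
{\bf 2a.} Assume $w(\cT)=1$. The Riemann--Hurwitz formula provides a ramified horizontal prime $E\notin\cT$ with $w(E)<e$. It is a ramified plane curve or belongs to $\cB\setminus\cT$, so it is bounded. Its backward orbit is infinite, since $E\notin\cT$. Among its first preimages we thus find $s=2\#\cB+2$ distinct horizontal plane curves $D_1,\dots,D_s$, with $\deg D_i$ and $w(D_i)$ bounded.

Let $f_i$ be an equation of $D_i$, and take a bounded embedded resolution of $\bigcup D_i$. The center of a prime of $\cB$ lies on at most two components of the total transform. We ask that $u=\prod f_i^{x_i}$ be homogeneous of degree zero and have order zero along all the components so obtained. These are fewer than $s$ linear conditions with bounded coefficients, so they have a bounded non-zero integer solution.

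The function $u$ has order zero along each prime of $\cB$. Its zeros on a general fiber therefore lie on the $D_i$. Hence its class $Q$ has bounded degree, and $Q\cdot P$ is positive and bounded.

If $Q\cdot F^*Q>0$, then $H=Q+F^*Q$ satisfies $H^2\ge2$, and~\eqref{e:hodge} gives $N\le(H\cdot L)(H\cdot P)$, which is bounded. Otherwise $F^*Q$ is proportional to $Q$. Then $Q=(Q\cdot P)\eta$ by~\eqref{e:conv}, and Lemma~\ref{l:axis} gives $N\le6d\,(Q\cdot P)$.

\smallskip
{\bf 2b.} Assume $w(\cT)=2$. Replacing $F$ by $F^2$, we may assume that each prime of $\cT$ is fixed. Choose a prime $B\in\cB\cap\cT$. It is a rational curve, of degree $\delta\le2$ over the base, and $F$ induces an automorphism $g_B$ of it. After base change to $B$, the set $\cT$ consists of two totally invariant sections. So $K\otimes_{\C(\varpi)}\C(B)=\C(B)(y)$, and $F$ lifts to
$$F'(x,y)=(g_B(x),\phi(x)\,y^e),\qquad\phi\in\C(B)^* .$$
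This lift commutes with the Galois group. Define a summable function on $B$ by
$$\xi(x)=\sum_{j\ge0}e^{-j-1}\ord_x(\phi\circ g_B^j).$$
It satisfies $\xi(g_B(x))\equiv e\,\xi(x)$ modulo $\Z$.

Let $\ell$ be the normalization of the base change of a very general line, and let $\pi:\ell\to B$ be the projection, of degree $N$. Let $Q$ be the push-forward to $K$ of the class of $y$, so that $Q\cdot P=\delta$. Then $\deg F^{k*}Q$ is the degree of $y\circ F'^k$ on $\ell$, which is half the number of its zeros and poles. We divide by $e^k$ and let $k\to\infty$. By~\eqref{e:conv} and Lemma~\ref{l:axis},
\begin{equation}\label{e:height}
0<\sum_{z\in\ell}\big|\ord_z(y)+\deg_z(\pi)\,\xi(\pi(z))\big|=2\delta\deg\eta\le\frac{24d}{N}.
\end{equation}

Call $x\in B$ \emph{good} if $B\to\P^1$ is unramified at $x$ and the corresponding fiber of $\varpi$ is reduced and irreducible. There are at most $\#\cA$ reducible fibers. There are at most three irreducible multiple fibers, by the Riemann--Hurwitz formula on a line. So the number $s$ of points which are not good is bounded. Write $\|\cdot\|$ for the distance to $\Z$. The support of $\xi$ is countable, so $\pi$ is unramified over its good points. Thus~\eqref{e:height} gives
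$$\|\xi(x)\|\le24d/N^2\quad\text{for every good point }x.$$

Suppose that $\xi(x)\notin\Z$ for a point $x$ whose orbit has more than $s$ elements. As long as $\|\xi\|<1/(2e)$, it is multiplied by $e$ along the orbit. So some point $x_1$ of the orbit has $\|\xi(x_1)\|\ge1/(2e)$. One of the points $g_B^{-j}(x_1)$ with $0\le j\le s$ is good, and there $\|\xi\|\ge1/(2e^{s+1})$. Hence $N^2\le48de^{s+1}$.

Otherwise, $\xi$ takes integer values except at points of period at most $s$. Then $(e^{s!}-1)\xi$ is integer valued, and~\eqref{e:height} gives $N\le24d(e^{s!}-1)$.
\end{proof}

\subsection{Proof of Theorem~A}\label{s:proofA}
Suppose $e\ge2$. In the first alternative of Proposition~\ref{p:fibers}, both claims of the theorem hold by Lemma~\ref{l:unique}(1). In the second one, they follow from Propositions~\ref{p:a2} and~\ref{p:a1}.

The case $e=1$ is essentially contained in~\cite{CDX}, and we include a short argument. A birational map which preserves a pencil has $\la=1$. Conversely, suppose $\la=1$. If $\deg F^n$ is unbounded, then $F$ preserves a pencil by~\cite[Theorem~0.2]{DF}. If $\deg F^n$ is bounded, then up to conjugacy $F$ lies in a commutative linear algebraic group of automorphisms. If this group is finite, an invariant function gives an invariant pencil. Otherwise we use the orbits of a connected one-dimensional subgroup.

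By~\eqref{e:xie}, we have $\la>1$ if and only if $\deg F^{2j}>4\deg F^j$ for some $j$. So every birational map of degree $d$ either preserves a pencil or satisfies one of these inequalities, and never both. Lemma~\ref{l:compact} concludes the proof. \qed

\section{Holomorphic models}

\subsection{Negative curves}
Intersection numbers on normal surfaces are taken in the sense of Mumford, and $\rho(X)$ is the rank of the group of numerical classes of Weil divisors. We use the following results of Nakayama~\cite{Nak}. See also~\cite[\S2]{JXZ} and~\cite[Theorem~5.1]{MZ}.

\begin{thm}\label{t:nak}
Let $F$ be a holomorphic self-map of degree $e\ge2$ of a normal Moishezon surface $X$. Let $S$ be a totally invariant reduced curve, possibly empty.
\begin{enumerate}
\item The surface $X$ is projective, its negative curves form a finite totally invariant set, and $(X,S)$ is log-canonical.
\item If $K_X$ is pseudo-effective, then $F$ is \'etale in codimension one. Moreover $X$ has a finite Galois cover $V$, \'etale in codimension one, which is an abelian surface or the product of an elliptic curve and a curve of genus at least two.
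\item If $K_X+S\sim_\Q0$, then $F$ is \'etale in codimension one outside $S$. Moreover $X$ has a finite Galois cover $V$, \'etale in codimension one, such that the preimage of $S$ is either smooth, or is the boundary of a toric structure on $V$.
\end{enumerate}
\end{thm}

\begin{prop}\label{p:neg}
Suppose $e\ge2$. If $F$ has a holomorphic model, then $F^{12!}$ has a holomorphic model without negative curves.
\end{prop}

\begin{proof}
Take a holomorphic model $X$ with $\rho(X)$ minimal. We claim that every cycle $C_1,\dots,C_k$ of negative curves under $F$ has length $k\le12$. Then each negative curve is totally invariant by $F^{12!}$, and we contract negative curves one at a time until none is left.

Put $S=\sum C_i$. There is a divisor $D=\sum t_iC_i$ with $t_i>0$ and $F^*D=\sqrt e\,D$, and the number $D\cdot t_iC_i$ does not depend on $i$. If this number were negative, $S$ could be contracted, contrary to the minimality of $\rho(X)$. So $D$ is nef.

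Put $\Delta=K_X+S$. We have $\Delta=F^*\Delta+R'$, where $R'$ is effective and has no component in $S$. The same formula for $F^k$, together with $F^k_*C_i=e^{k/2}C_i$, gives $\Delta\cdot C_i\le0$. By adjunction and log-canonicity, each connected component of $S$ is a chain or a cycle of curves. Recall that $F$ acts transitively on the vertices of the dual graph.

\smallskip
\noindent{\bf 1.} Suppose that the connected components are chains. Then each has at most two curves. If there are several components, they support proportional isotropic divisors by the Hodge index theorem. Since $X$ is rational, they are fibers of a fibration. This fibration is invariant, with $a=\sqrt e>1$, so it has at most two fibers in a finite totally invariant set. Hence $k\le4$.

\smallskip
\noindent{\bf 2.} Suppose that $S$ contains a cycle. Its reduced total transform on a resolution has positive arithmetic genus, so $\Delta$ is linearly equivalent to an effective divisor. The formula $\Delta=F^{n*}\Delta+\sum_{j<n}F^{j*}R'$ then forces $R'=0$. Thus $F^*\Delta\equiv\Delta$, which gives $\Delta^2=\Delta\cdot D=0$. So $\Delta$ is proportional to $D$. Comparing eigenvalues gives $\Delta\equiv0$, and hence $\Delta\sim0$.

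By Theorem~\ref{t:nak}(3), the surface $X\setminus S$ is the quotient of $(\C^*)^2$ by a finite group $G$ acting freely in codimension one. We may assume that $G$ contains no translation. In the fundamental group of the smooth locus of $X\setminus S$, the subgroup $\pi_1((\C^*)^2)$ is then the set of elements with finitely many conjugates. As $F$ induces an injective endomorphism with image of finite index, it preserves this subgroup. So $F$ lifts to a translate of a monomial map.

The $C_i$ correspond to $G$-orbits of rays in $\Q^2$, and these rays have finite orbits under the matrix of the monomial map. Elements of finite order in $\mathrm{PGL}_2(\Q)$ have order at most $6$, so a finite orbit of rays has at most $12$ elements. Hence $k\le12$.
\end{proof}

\subsection{Totally invariant primes}
A \emph{corner} of a simple normal crossing divisor is a point where two components meet. A prime is \emph{monomial} if it is obtained by repeatedly blowing up corners.

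We consider the following situation. Let $X$ be a model and $\cT\subset\cD(X)$ a finite set. We assume that each $E\in\cT$ is totally invariant with $r(E)\ge2$, and that $F$ is a finite self-map of the germ of $X$ along $E$.

Let $Y$ be a smooth model with $\cD(X)\subset\cD(Y)\cup\cT$. Let $D\subset Y$ be a simple normal crossing divisor containing all curves of $Y$ which are not in $\cD(X)$ or are branch primes of $F^2$. Let $\pi:Y_1\to Y$ be a sequence of blow-ups such that $F:Y_1\to Y$ is holomorphic. Finally, let $D_1\subset Y_1$ be a simple normal crossing divisor containing $\pi^{-1}(D)$, $F^{-1}(D)$ and the curves contracted by $\pi$.

\begin{prop}\label{p:skeleton}
Each $E\in\cT\setminus\cD(Y_1)$ is a monomial prime centered at a corner $y_1$ of $D_1$, which both $F$ and $\pi$ send to the same corner of $D$. Let $M_F$ and $M_\pi$ be the matrices of exponents of these two maps at $y_1$. Then one of the following holds.
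\begin{enumerate}
\item The matrix $M_F-m(E)M_\pi$ is non-zero, and its kernel is spanned by the weights of $E$.
\item One has $m(E)^2=e$, and both components of $D_1$ through $y_1$ are totally invariant.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that the primes of $\cT\setminus\cD(Y)$ are monomial for $(Y,D)$. Blow up corners as long as one of them is the center of a prime of $\cT$, and keep the notation $(Y,D)$ for the result. Suppose that some prime of $\cT$ is still centered at a point $y$. Adding a smooth germ to $D$ if necessary, we may assume that $y$ is a smooth point of $D$.

Let $Y'\to Y$ be the minimal sequence of blow-ups extracting $\cT$. Then $Y'\to X$ is a morphism. The curves over $y$ form a tree, which we root at the strict transform of $D$. Choose $E\in\cT$ in this tree as far as possible from the root, and let $z_0\in E$ be the point leading to the root.

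No prime of $\cT$ lies beyond $E$. By minimality, the curves beyond $E$ are therefore those that occur in the extraction of $E$ alone. That extraction ends with one blow-up of a smooth point of the total transform, followed by blow-ups of corners. So the curves beyond $E$ form a chain, possibly empty, attached at a single point $z_\infty$.

This chain is contracted in $X$. It meets no other contracted curve, and no branch curve of $F^2$ on $X$ except possibly $E$. Hence $X$ is smooth along $E\setminus\{z_0,z_\infty\}$, and near $z_\infty$ the pair $(X,E)$ is the quotient of $(\C^2,\{z_2=0\})$ by a cyclic group acting freely off the origin. Moreover, no branch curve of $F^2$ other than $E$ meets $E\setminus\{z_0\}$.

Let $h$ be the map induced by $F$ on the normalization of $E$. A finite cover of a smooth germ which is branched only along a smooth curve has the form $(z_1,z_2^m)$. So $h^2$ is unbranched outside $\{z_0,z_\infty\}$. Since $\deg h\ge2$, the point $z_\infty$ exists, and $h$ is totally ramified over $z_0$ and $z_\infty$. The images of these two points are critical values of $h^2$, so $h$ permutes them. Thus $h^2$ fixes $z_\infty$ with local degree $r(E)^2>1$.

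On the other hand, the germ of $F^2$ at $z_\infty$ lifts to a finite germ of $\C^2$ branched only along $\{z_2=0\}$. This lift restricts to an isomorphism of that curve. So $h^2$ has local degree one at $z_\infty$, a contradiction.

\smallskip
We return to the original pair $(Y,D)$ and take $E\in\cT\setminus\cD(Y_1)$. Write $A$ for log-discrepancies. The logarithmic Jacobian divisor $J$ of $F:(Y_1,D_1)\to(Y,D)$ is effective, and
$$A_{Y_1,D_1}(E)+\ord_E(J)=m(E)\,A_{Y,D}(E)=0 .$$
So $E$ is monomial at a corner $y_1$, and $J$ avoids $y_1$. The same holds for $\pi$. Both maps are therefore monomial at $y_1$ in suitable local coordinates, with invertible matrices.

The weights $v$ of $E$ satisfy $M_Fv=m(E)M_\pi v$. Moreover $|\det M_\pi|=1$ and $|\det M_F|=m(E)r(E)=e$. If we are not in case (1), then $M_F=m(E)M_\pi$, so $m(E)^2=e$. Each component $E'$ of $D_1$ through $y_1$ is then fixed, with $m(E')r(E')\ge|\det M_F|=e$. So it is totally invariant.
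\end{proof}

\subsection{Proof of Theorem~C}
By Lemmas~\ref{l:model} and~\ref{l:unique}(1), we may replace $F$ by a bounded iterate. By Proposition~\ref{p:neg}, we may then start from a holomorphic model $X$ without negative curves. Put
$$\cA=\cD(\P^2)\setminus\cD(X),\qquad\cB=\cD(X)\setminus\cD(\P^2).$$
Computing the Picard number of a common resolution gives $\#\cB=\#\cA+\rho(X)-1$.

\medskip
\noindent{\bf 1.} We show that $\rho(X)\le10$, that the chains in $\cA$ satisfy the hypothesis of Lemma~\ref{l:graph}, and that no totally invariant curve $E\subset X$ has $r(E)=1$. Such a curve would satisfy $F^*E=eE$. Note that the centers on $X$ of a chain in $\cA$ are points $p_i$ with $F^{-1}(p_{i+1})=\{p_i\}$.

\smallskip
{\bf 1a.} Suppose that $K_X$ is pseudo-effective, and apply Theorem~\ref{t:nak}(2). No curve of $X$ is ramified, which gives the last claim.

If $V$ is abelian, then $\rho(X)\le4$, and the local fundamental groups of $X$ are finite subgroups of $\mathrm{GL}_4(\Z)$. If $V$ is a product, then $X$ has an elliptic fibration with irreducible fibers, so $\rho(X)\le10$. In that case a stabilizer contains no reflection, so it acts faithfully on the tangent line to the elliptic factor and has order at most $6$. In both cases the local fundamental groups have bounded order. This order is multiplied by $e$ from $p_i$ to $p_{i+1}$, so chains have bounded length.

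\smallskip
{\bf 1b.} Suppose that $K_X$ is not pseudo-effective. Then $h^2(\mathcal O_X)=0$, and the Leray spectral sequence of a resolution shows that $X$ has rational singularities. It is therefore $\Q$-factorial. By the cone theorem, either $\rho(X)=1$, or $\rho(X)=2$ and $X$ has a rational fibration $\varpi$. In the second case we replace $F$ by $F^2$, so that both boundary rays of the nef cone are invariant. Our hypothesis then gives $a\ge2$.

If $\rho(X)=1$ or $b\ge2$, then $\la<e$. So no curve satisfies $F^*E=eE$, no invariant pencil has $a=1$, and Proposition~\ref{p:chain} bounds the chains.

Suppose $b=1$, and let $\theta$ span the second boundary ray. Then $F^*\theta=\theta$ and $F_*\theta=e\theta$. So $(1-e)K_X\cdot\theta=R\cdot\theta$, where $R$ is the ramification divisor. If the base map $g$ had a non-empty finite totally invariant set, $R$ would contain a fiber, and we would get $K_X\cdot\theta<0$. The contraction of $\theta$ would then be an invariant rational fibration with $a=1$, which is excluded. So $g$ has no such set.

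A totally invariant curve with $F^*E=eE$ would be a fiber, so none exists. For a chain, each $\varpi(p_i)$ except the last is a totally ramified point of $g$. There are at most two such points, and they form no cycle. So chains have length at most two.

\medskip
\noindent{\bf 2.} The preimages of a curve of $\cA\setminus\Sigma$ lie in $\cA$. By Lemma~\ref{l:graph}, the set $\cA^+$ is bounded. The set $\cA\setminus\cA^+$ is totally invariant and consists of unramified curves. If it contained a curve $C$, we could extract $C$ from $X$ and obtain $F^{k*}C=C$ with $C^2<0$, for some $k\ge1$. This is impossible since $e\ge2$. Hence $\cA$ is bounded.

It follows that $\#\cB$ is bounded. By Lemma~\ref{l:exc}, $\cB$ is the union of a bounded set and a totally invariant set $\cT$. After a further bounded iteration, each $E\in\cT$ is totally invariant, and $r(E)\ge2$ by Step~1.

\medskip
\noindent{\bf 3.} We can now choose the pairs $(Y,D)$ and $(Y_1,D_1)$ of Proposition~\ref{p:skeleton} to be bounded, with $Y$ dominating $\P^2$. The primes of $\cT$ which lie in $\cD(Y_1)$ or fall under case (1) are bounded.

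Let $\Gamma$ be the set of corners at which case (2) occurs. Define $\cD'$ from $\cD(X)$ by removing all primes centered in $\Gamma$, and adding the two components of $D_1$ through each point of $\Gamma$. The primes removed belong to $\cT$. So $\cD'$ is totally invariant, and it differs from $\cD(\P^2)$ by a bounded set.

It remains to see that $\cD'$ is the set of curves of a model. Let $Z\to Y_1$ be a sequence of blow-ups extracting $\cT$. The curves of $Z$ outside $\cD'$ fall into two sets: those lying over $\Gamma$, and the remaining ones, which are contracted in $X$. Both sets are negative definite. They are disjoint, because a curve of $Y_1$ which is contracted in $X$ lies in $D_1$, and the components of $D_1$ through $\Gamma$ belong to $\cD'$. We can thus contract both sets, and Lemma~\ref{l:model} concludes the proof. \qed

\subsection{Skew products}\label{s:skew}

\begin{prop}\label{p:skew}
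One can decide whether a map over $\overline\Q$ with $e\ge2$, which preserves a given rational pencil with $a=1$, has a holomorphic model.
\end{prop}

\begin{proof}
Choose a ruled surface $Y_0$ for the pencil, and denote its fibers by $Y_x$. By Lemma~\ref{l:model} we may replace $F$ by an iterate. So we assume that $g$ is the identity or has infinite order. Then all its periodic points are fixed.

We claim that $F$ has a holomorphic model if and only if there are primes $E_x$ over the points $x\in\P^1$ such that
\begin{equation}\label{e:family}
F^{-1}(E_{g(x)})=\{E_x\}\text{ for all }x,\qquad E_x=Y_x\text{ for almost all }x .
\end{equation}
Given such primes, we extract them and contract the other curves in their fibers. Conversely, let $X$ be a holomorphic model. The normalized graph of $\varpi$ is again holomorphic, since its curves are those of $X$ together with the horizontal primes. The curves in its reducible fibers form a finite totally invariant set, which is empty by Lemma~\ref{l:unique}(2) applied to an iterate. Its fibers therefore satisfy~\eqref{e:family}.

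Let $\Delta$ be the finite computable set of points $x$ with $F^{-1}(Y_{g(x)})\ne\{Y_x\}$. We test~\eqref{e:family} separately on each orbit of $g$ which meets $\Delta$.

Consider an infinite orbit. The orbit problem for a M\"obius map over $\overline\Q$ is decidable, so we can find the first point $x$ and the last point $g^{n-1}(x)$ of this orbit in $\Delta$. The required primes exist if and only if $F^{-n}(Y_{g^n(x)})=\{Y_x\}$.

Consider a fixed point $x$. A totally invariant prime $E$ over $x$ has $m(E)=1$ and $r(E)=e$. Apply Proposition~\ref{p:skeleton} with $\cT=\{E\}$ to the model obtained from $Y_0$ by replacing $Y_x$ with $E$. The pairs $(Y,D)$ and $(Y_1,D_1)$ can be computed without knowing $E$, by including $Y_x$ in $D$. Case (2) does not occur, since $m(E)^2\ne e$. So $E$ belongs to a finite computable list, which we test.
\end{proof}

\begin{rmk*}
Take $F(x,y)=(tx,(x-1)y^2)$ with $t\in\C^*$, so that $\Delta=\{1,\infty\}$. If $t$ is not a root of unity, the test fails on the orbit of $1$. If $t$ has order $p$, then $F^p=(x,\phi(x)y^{2^p})$. Over each point $x_0$, the monomial valuation giving weight $1$ to a local parameter at $x_0$ and weight $-\ord_{x_0}(\phi)/(2^p-1)$ to $y$ is totally invariant. So $F$ has a holomorphic model exactly when $t$ is a root of unity. This is not a constructible condition, and Theorem~C fails for this family.
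\end{rmk*}

\subsection{Proof of Theorem~D}
By Theorem~A, the existence of an invariant pencil is an effectively constructible condition, so it is decidable. When $e\ge2$, Theorem~A also allows us to find the invariant pencil with $a=1$ if there is one, and we can compute its genus. We then decide the existence of a holomorphic model by Theorem~C or by Proposition~\ref{p:skew}.

Suppose now that $F$ is birational, and let $X$ be a smooth projective model. Write $I(F)$ for the indeterminacy set. A \emph{connection} is a sequence $x_0,\dots,x_n$ with $x_0\in I(F^{-1})$ and $x_n\in I(F)$, such that $F$ is a local isomorphism from $x_i$ to $x_{i+1}$ for all $i<n$. Its points are distinct. We use the following results of~\cite[Theorems 0.1, 0.2 and 0.4]{DF}.
\begin{itemize}
\item Blowing up a connection decreases the number of base points of $F$. If there is no connection, then $F$ is algebraically stable: its action on $\mathrm{NS}(X)$ is compatible with iteration.
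\item On a stable model with $\la=1$, the map $F$ has a holomorphic model unless the norms of the powers of this action grow linearly.
\item On a stable model with $\la>1$, the map $F$ has a holomorphic model if and only if the leading eigenvector is isotropic.
\end{itemize}
It thus suffices to compute a bound for the length $n$ of a connection on $X$.

This is possible if $x_0$ lies on a given periodic curve. Indeed, we are then reduced to the orbit problem for an automorphism of the normalization of that curve. Such an automorphism has finite order, or is a M\"obius map, or is a translation of an elliptic curve. In the last two cases the problem is solved by a direct computation or by canonical heights.

\smallskip
\noindent{\bf 1.} Suppose $\la=1$. By \S\ref{s:proofA} we can find an invariant pencil, and we may assume that it is a fibration on $X$. If $\varpi(x_0)$ is not periodic, the equation $g^n(\varpi(x_0))=\varpi(x_n)$ determines $n$. Otherwise, consider a curve through $x_0$ in its fiber. Either it is contracted by a computable iterate, which bounds $n$, or it is periodic.

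\smallskip
\noindent{\bf 2.} Suppose $\la>1$. Let $H$ be very ample on $X$, and put $\Theta_k=F^{k*}H+F^k_*H$. We have $F^{k*}H\cdot H\sim\mathrm{const}\cdot\la^k$ by~\cite{BFJ}. For fixed $t$ and large $k$, the class $\Theta_k-tH$ thus has positive self-intersection and positive degree, and so it is big.

We claim that every irreducible curve $Z\subset X$ has one of the following properties:
\begin{itemize}
\item[(i)] $Z$ is contracted by some $F^l$ with $l\in\Z$;
\item[(ii)] $Z$ is periodic;
\item[(iii)] $F^l(Z)$ is a curve with $H\cdot F^l(Z)\ge3\,H\cdot Z$ for some $l\in\Z$.
\end{itemize}
Otherwise the $Z_l=F^l(Z)$ are distinct curves of degree less than $c=3\,H\cdot Z$. Choose $k$ such that $\Theta_k-2cH$ is big. The classes of the $Z_l$ take finitely many values. So do their orders along the finitely many primes onto which $F^{\pm k}$ contracts curves of $X$. Hence for some $l\ne l'$ there is a function $u$ with divisor $Z_l-Z_{l'}$, such that $u\circ F^{\pm k}$ has divisor $Z_{l\mp k}-Z_{l'\mp k}$. Its class $Q$ satisfies $2c\le2c\,H\cdot Q\le\Theta_k\cdot Q<2c$, which is absurd. This proves the claim.

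Let $h$ be a Weil height for $H$. We search for $k$ and for an effective divisor in a multiple of $\Theta_k-3H$. The height machine, which is effective~\cite[\S B.3]{HS}, then gives a curve $Z$ and a constant $C$ such that
$$h(F^k(x))+h(F^{-k}(x))\ge3h(x)-C$$
for all $x\notin Z$ at which $F^{\pm k}$ are defined. For each component of $Z$ we search for one of (i), (ii), (iii). On a component of type (iii), we obtain $h(F^l(x))\ge2h(x)-C$ after increasing $C$. Let $k_1$ be the maximum of $k$ and of the integers $|l|$ found.

Let $x_j$ be a point of maximal height in a connection. If $j\le k_1$ or $j\ge n-k_1$, then $x_j$ lies in a finite computable set. Otherwise $F^l$ is a local isomorphism at $x_j$ for $|l|\le k_1$, so $x_j$ lies on no component of type (i). If it lies on a component of type (ii), then $x_0$ lies on a curve of the same cycle, and $n$ is bounded as above. In the remaining cases our inequalities give $h(x_j)\le C$.

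Thus, unless $n$ has already been bounded, all points of the connection have computably bounded height. They are distinct and defined over a fixed number field, so Northcott's theorem bounds $n$. \qed

\begin{thebibliography}{CDX}

\bibitem[BK]{BK} E.~Bedford and K.~Kim. Periodicities in linear fractional recurrences: degree growth of birational surface maps. Michigan Math. J. 54 (2006).

\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson. Degree growth of meromorphic surface maps. Duke Math. J. 141 (2008).

\bibitem[Can]{Can} S.~Cantat. Invariant hypersurfaces of endomorphisms in holomorphic dynamics. Math. Res. Lett. 17 (2010).

\bibitem[CC]{CC} S.~Cantat and Y.~Cornulier. Commensurating actions of birational groups and groups of pseudo-automorphisms. J. \'Ec. polytech. Math. 6 (2019).

\bibitem[CDX]{CDX} S.~Cantat, J.~D\'eserti and J.~Xie. Three chapters on Cremona groups. arXiv:2007.13841.

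\bibitem[CD]{CD} F.~Cossec and I.~Dolgachev. Enriques surfaces I. Birkh\"auser, 1989.

\bibitem[DJ]{DJ} M.~Dabija and M.~Jonsson. Endomorphisms of the plane preserving a pencil of curves. Internat. J. Math. 19 (2008).

\bibitem[DGL]{DGL} N.-B.~Dang, R.~Grigorchuk and M.~Lyubich. Self-similar groups and holomorphic dynamics: renormalization, integrability, and spectrum. arXiv:2010.00675.

\bibitem[DF]{DF} J.~Diller and C.~Favre. Dynamics of bimeromorphic maps of surfaces. Amer. J. Math. 123 (2001).

\bibitem[Fav]{Fav} C.~Favre. Holomorphic self-maps of singular rational surfaces. Publ. Mat. 54 (2010).

\bibitem[FP]{FP} C.~Favre and J.~V.~Pereira. Foliations invariant by rational maps. Math. Z. 268 (2011).

\bibitem[HS]{HS} M.~Hindry and J.~Silverman. Diophantine geometry: an introduction. Springer, 2000.

\bibitem[JXZ]{JXZ} J.~Jia, J.~Xie and D.-Q.~Zhang. Surjective endomorphisms of projective surfaces: the existence of infinitely many dense orbits. arXiv:2005.03628.

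\bibitem[Kaw]{Kaw} S.~Kawaguchi. Projective surface automorphisms of positive topological entropy from an arithmetic viewpoint. Amer. J. Math. 130 (2008).

\bibitem[LN]{LN} A.~Lins Neto. Some examples for the Poincar\'e and Painlev\'e problems. Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\bibitem[MZ]{MZ} S.~Meng and D.-Q.~Zhang. Kawaguchi--Silverman conjecture for certain surjective endomorphisms. arXiv:1908.01605.

\bibitem[Mil]{Mil} J.~Milnor. On Latt\`es maps. In Dynamics on the Riemann sphere, Eur. Math. Soc., 2006.

\bibitem[MP]{MP} R.~Miranda and U.~Persson. On extremal rational elliptic surfaces. Math. Z. 193 (1986).

\bibitem[Nak]{Nak} N.~Nakayama. On normal Moishezon surfaces admitting non-isomorphic surjective endomorphisms. RIMS preprint 1923, 2020.

\bibitem[PP]{PP} The Poincar\'e problem for rational first integrals. Preprint, arXiv:2612.32200.

\bibitem[Sal]{Sal} S.~Saleh. Rational self-maps of projective surfaces with a regular iterate. arXiv:2509.05194.

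\bibitem[Xie]{Xie} J.~Xie. Algebraic dynamics and recursive inequalities. arXiv:2402.12678.

\end{thebibliography}

\end{document}
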